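\documentclass[10pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\wh}{\widehat}
\newcommand{\FF}{\mathbb F}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\bq}{\mathbf q}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\FS}{\mathrm{FS}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\Xw}{X_{\mathrm{wr}}}
\newcommand{\E}{\mathcal E}
\newcommand{\N}{\mathcal N}
\newcommand{\R}{\mathsf R}
\newcommand{\T}{\mathsf T}
\DeclareMathOperator{\Lift}{Lift}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Au}{Au}
\DeclareMathOperator{\NEvs}{NEvs}
\DeclareMathOperator{\SL}{SL}

\title[Stability and endoscopy for unipotent packets]{Stability and endoscopy for unipotent $L$-packets and ABV-packets}
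\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be any $p$-adic field. We prove that Lusztig's $L$-packets of unipotent representations, suitably normalised, are stable for every adjoint group that splits over an unramified extension of $F$, and that their infinitesimal parameters are those of Fargues and Scholze. For split adjoint groups we also prove the endoscopic character identities. The same statements about stability and endoscopy follow for unipotent ABV-packets. The results include $F_4$, $E_6$, $E_7$ and $E_8$, with no restriction on $p$.
\end{abstract}

\maketitle

\section{Introduction}

Arthur's conjectures call for packets of representations of a $p$-adic group that carry stable distributions and are related by endoscopic transfer. Vogan \cite{Vo} proposed a microlocal construction of such packets, developed in \cite{CFMMX} under the name of ABV-packets. Cunningham, Fiori and Zhang \cite{CFZ} computed them at the subregular infinitesimal parameter of $G_2$. Their stability theorem \cite[Theorem 1.2]{CFZ} assumes that the tempered $L$-packet with component group $S_3$ is stable. They also draw attention to the analogous packets of $F_4$ and $E_8$, with component groups $S_4$ and $S_5$. All these packets consist of unipotent representations, which suggests the following question.

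\begin{quotation}\itshape
Are the $L$-packets and ABV-packets of unipotent representations stable, and do they satisfy the endoscopic character identities, for every group and every $p$?
\end{quotation}

Some cases are known. For $G_2$, Takanashi has proved the tempered endoscopic character relations by means of triality \cite{Ta1}; see \cite{Ta2} for its Arthur packets. For $\mathrm{SO}_{2n+1}$ and large $p$, tempered unipotent packets are stable by M\oe glin and Waldspurger \cite{MW}, and satisfy the endoscopic identities by Waldspurger \cite{Wa}. Arthur's packets for classical groups \cite{Ar13} are stable by construction, and they are identified with ABV-packets in \cite{CHL}, under a twisted Kazhdan--Lusztig hypothesis. For $F_4$, $E_6$, $E_7$ and $E_8$ we know of no earlier proof, even for large $p$. In the recent work of Ciubotaru and Okada \cite{CO26}, for instance, the stability of tempered packets is a hypothesis.

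We prove stability for all adjoint groups that split over an unramified extension, and the endoscopic identities for all split adjoint groups.

\subsection{Unipotent $L$-packets}

Let $F$ be a finite extension of $\mathbb Q_p$, with residue field $\FF_q$ and absolute Galois group $\Gamma$. Let $G$ be an adjoint group over $F$ that splits over an unramified extension, and put $Z=Z(\wh G)^\Gamma$. As an inner form of a quasi-split group, $G$ determines a character of $Z$. An \emph{enhancement} of an unramified parameter $\phi:W_F\times\SL_2\to{}^LG$ is an irreducible representation $\rho$ of $\pi_0Z_{\wh G}(\phi)$ on which $Z$ acts by that character.

Lusztig \cite{Lu95a,Lu02} parametrised the irreducible unipotent representations $\pi(\phi,\rho)$ of $G(F)$ by these pairs. Let $I(\phi,\rho)$ be the standard module of $\pi(\phi,\rho)$; the two coincide when $\phi$ is bounded. For $h\in Z_{\wh G}(\phi)$ of finite order, define the virtual characters
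\[
\Theta(\phi,h)=\sum_\rho \tr\rho(h)\,I(\phi,\rho),\qquad S(\phi)=\Theta(\phi,1).
\]
The parametrisation involves some choices. For example, on each Bernstein block it may be twisted by a weakly unramified character, that is, a character of $G(F)$ trivial on all parahoric subgroups. Our theorems remove this freedom.

\subsection{Main results}

Write $\lambda_\phi$ for the infinitesimal parameter of $\phi$, and $\FS(\pi)$ for the semisimple parameter that Fargues and Scholze \cite{FS} attach to $\pi$.

\begin{theorem}[See Section~\ref{ssec:stable}]\label{thm:A}
Let $G$ be an adjoint group that splits over an unramified extension of $F$. After twisting Lusztig's parametrisation on each block by a weakly unramified character of $G(F)$, the following hold for every unramified $\phi$:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\FS(\pi(\phi,\rho))=\lambda_\phi$ for every $\rho$;
\item $S(\phi)$ is a stable distribution.
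\end{enumerate}
\end{theorem}

No twisting occurs for $G_2$, $F_4$ and $E_8$. In particular, the $S_4$-packet and the $S_5$-packet mentioned above are stable.

If $G$ is split, then $h$ determines a split endoscopic group $H$ with $\wh H=Z_{\wh G}(h)$, and $\phi$ is also a parameter for $H$. Let $S^H(\phi)$ be the stable character obtained from Theorem~\ref{thm:A} for $H_\ad$ by pull-back and an unramified twist. Let $\Lift_h$ be Langlands--Shelstad transfer from $H$ to $G$, with the Whittaker normalisation.

\begin{theorem}[See Sections~\ref{ssec:endo} and~\ref{ssec:several}]\label{thm:B}
Let $G$ be split and adjoint. There is a unique normalisation of Lusztig's parametrisation such that
\begin{equation}\label{eq:ECI}
\Lift_h S^H(\phi)=\Theta(\phi,h)
\end{equation}
for every unramified $\phi$ and every $h\in Z_{\wh G}(\phi)$ of finite order. It satisfies Theorem~\ref{thm:A}. The $S(\phi)$ form a basis of the space of stable unipotent virtual characters.
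\end{theorem}

Let $\mathcal P(\pi)$ be the simple perverse sheaf attached to $\pi$ on the variety of parameters with a given infinitesimal parameter. Its support is the closure of an orbit $C_\pi$. With $\NEvs$ the normalised vanishing cycles functor of \cite{CFMMX}, the distribution of the ABV-packet of an orbit $C$ is
\[
\Theta_C=\sum_\pi(-1)^{\dim C-\dim C_\pi}\operatorname{rank}\bigl(\NEvs_C\mathcal P(\pi)\bigr)\,\pi .
\]
If $C$ comes from an Arthur parameter $\psi$ and $h\in Z_{\wh G}(\psi)$ has finite order, define $\Theta_{\psi,h}$ by replacing the rank with the trace of $h$, as in \cite{CFZ2}. Define $\Theta^H_{\psi,1}$ from $H_\ad$ by pull-back and twist.

\begin{theorem}[See Section~\ref{ssec:ABV}]\label{thm:C}
In the setting of Theorem~\ref{thm:A}, every $\Theta_C$ is stable. In the setting of Theorem~\ref{thm:B}, the $\Theta_C$ form a basis of the stable unipotent virtual characters, and $\Lift_h\Theta^H_{\psi,1}=\Theta_{\psi,h}$ for every unramified Arthur parameter $\psi$.
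\end{theorem}

At the subregular infinitesimal parameter of $G_2$, the $\Theta_C$ are the four distributions $\Theta_\psi$ of \cite{CFZ}.

\subsection{Strategy of the proof}

The formula of Hansen, Kaletha and Weinstein \cite{HKW} shows that averaging over stable classes preserves Fargues--Scholze parameters. This use of their formula is due to Fu \cite{Fu}, Kazhdan and Varshavsky \cite{KV25}, and Hansen \cite{Han}.

We combine it with integrality and a congruence to show that certain sums of Deligne--Lusztig functions are stable for every $p$. For large $p$ such results go back to \cite{DR,KV06}. It follows that the sum of all unipotent discrete series, weighted by formal degree, is stable; the weighting is Shahidi's idea \cite{Sh}. We then bound the norm of each Fargues--Scholze component of this sum from below. The bounds add up to the norm of the whole sum, so all are equalities, and this leads to Theorem~\ref{thm:A}.

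For Theorem~\ref{thm:B} we compare Jacquet modules and elliptic norms, as M\oe glin does for classical groups \cite{Mo}. This leaves only the packets with several supercuspidal members. We treat those with a $p$-adic version of Asai's twisting operator. Theorem~\ref{thm:C} then follows by the fixed point argument of \cite{ABV}; compare \cite{CHL}.

\subsection{Structure of the paper}

Section~\ref{sec:main} lists the results that we quote and proves the three theorems. It uses Propositions~\ref{prop:e}, \ref{prop:D} and~\ref{prop:twist}. These are proved in Section~\ref{sec:DL}, which does not depend on the theorems.

\subsection{Other groups}

Stability is preserved by twisting and by pull-back along $G\to G_\ad$, so Theorem~\ref{thm:A} also supplies stable characters for non-adjoint groups. We do not prove the endoscopic identities or the basis statement for non-split or non-adjoint groups. In those cases the second half of the question remains unanswered here.

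\section{Main results on admissible representations}\label{sec:main}

All groups over $F$ are connected reductive and split over an unramified extension. We identify virtual representations, with complex coefficients, with their characters. Parabolic induction $i_M^G$ and the Jacquet functors $r_P$ are normalised, and $\Au$ is the Aubert involution. The group of weakly unramified characters is $\Xw(G)=Z(\wh G)_\Fr$.

Fix $\Fr\in W_F$ with $|\Fr|=q$, and normalise class field theory so that $\Fr$ corresponds to the inverse of a uniformiser. We write an unramified parameter as $\phi=(t,x)$, where $t=\lambda_\phi(\Fr)$ and
\[
x\in V_t=\{y\in\Lie\wh G:\Ad(t)y=qy\}
\]
is the nilpotent element of its $\SL_2$. Every element of finite order in $Z_{\wh G}(t,x)$ is conjugate into $Z_{\wh G}(\phi)$, so $\Theta(t,x,h)$ makes sense for all such elements $h$. Put $A_\phi=\pi_0(Z_{\wh G}(\phi)/Z)$. For quasi-split $G$ the enhancements are the irreducible representations of $A_\phi$. A discrete parameter is determined by $\lambda_\phi$, because $x$ lies in the open orbit of $V_t$.

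\subsection{Lusztig's classification}\label{ssec:L}

For a facet $\mathfrak f$ of the building, let $P_\mathfrak f$ be the parahoric subgroup, $P_\mathfrak f^+$ its pro-unipotent radical and $\bar P_\mathfrak f$ its reductive quotient. If $G(F)$ has compact centre and $\pi$ is unipotent, consider
\begin{equation}\label{eq:deg}
\sum_{\mathfrak f \bmod G(F)}\frac{(-1)^{\dim\mathfrak f}\dim\pi^{P_\mathfrak f^+}}{[\operatorname{Stab}_{G(F)}\mathfrak f:P_\mathfrak f]\;|\bar P_\mathfrak f(\FF_q)|_{p'}} .
\end{equation}
For tempered $\pi$ this is the formal degree $d(\pi)$ if $\pi$ is square-integrable, and $0$ otherwise \cite{SS}. Replace the degrees of unipotent characters and the group orders in \eqref{eq:deg} by the usual polynomials in a variable $\bq$. This gives a rational function $d_\pi(\bq)$.

We use the classification in the form of \cite{So23}, for a group together with its Levi subgroups. It is needed for adjoint groups, and for quasi-split groups with compact centre. It has the following properties.

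\begin{enumerate}[label=(L\arabic*),leftmargin=*]
\item\label{L1} \cite[Theorem 1]{So23} It is the usual correspondence for tori. It is equivariant for $\Xw$ and for conjugation of Levi subgroups, and it respects cuspidal supports. The representation $\pi(\phi,\rho)$ is supercuspidal, essentially square-integrable or tempered exactly when $(\phi,\rho)$ is cuspidal, discrete or bounded, respectively. For a Levi subgroup $M$,
\[
i_M^GI^M(\phi,\rho_M)=\sum_\rho[\rho:\rho_M]\,I(\phi,\rho).
\]
In particular $i_M^G\Theta^M(\phi,h)=\Theta(\phi,h)$ for $h\in Z_{\wh M}(\phi)$.

\item\label{L2} \cite[Corollary 10.7]{Lu95b}, \cite[Theorem 5.4]{So25} The Kazhdan--Lusztig formula holds. With $\mathcal P(\pi)^\sharp=\mathcal P(\pi)[-\dim C_\pi]$, it reads
\[
\Theta(t,x,h)=\sum_\pi\tr\bigl(h,\mathcal P(\pi)^\sharp_x\bigr)\,\pi .
\]

\item\label{L3} \cite{FOS22} Formal degrees in a discrete packet are proportional to $\dim\rho$. If the centre is compact and $\pi=\pi(\phi,\rho)$ is tempered, then
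\[
d_\pi(\bq)=\frac{\dim\rho}{|A_\phi|}\,\gamma_\phi(\bq)\quad\text{for discrete }\phi,\qquad d_\pi(\bq)=0\quad\text{otherwise}.
\]
Here $\gamma_\phi$ is $\pm\gamma(0,\Ad\circ\phi)$ with $q$ replaced by $\bq$, times a factor that depends only on ${}^LG$. The identity for numerical $q$ gives the identity of rational functions, because the Hecke algebra modules vary continuously with $q$ and so have constant parahoric multiplicities; see \cite{Re00,CO15}.

\item\label{L4} \cite{Re02,So25b} Let $G$ be quasi-split with compact centre, with a fixed hyperspecial subgroup, and let $\phi$ be discrete. Let $\pi_\phi$ be the irreducible Aubert dual of the spherical representation with Satake parameter $\lambda_\phi$. Then $\pi_\phi=\pi(\phi,\rho)$ with $\dim\rho=1$.

\item\label{L5} Let $G$ be adjoint and let $\sigma$ be a supercuspidal unipotent representation of a Levi subgroup $M$, with parameter $\phi_\sigma$.
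\begin{enumerate}[label=(\roman*)]
\item \cite[Theorems 1 and 2]{FOS20} If $M=G$ is absolutely simple, then, up to $\Xw(G)$, $\phi_\sigma$ is the only discrete unramified $\phi$ with $\gamma_\phi$ proportional to $d_\sigma$. In general $\phi_\sigma$ is obtained, up to $\Xw(M)$, from the simple factors of $M_\ad$.
\item \cite{FOS22} If $M$ is maximal in a Levi subgroup $L$, then Harish-Chandra's function $\mu^L$ on the unramified twists of $\sigma$ has the same poles as the $\gamma$-factor at $0$ of $\Lie\wh L/\Lie\wh M$.
\item \cite[\S1]{Lu95a}, \cite[\S3]{So23} The block of $\sigma$ is the module category of an extended affine Hecke algebra whose parameters all exceed $1$. Its lattice $X$ is the character lattice of the torus of unramified twists of $\sigma$. If $R\subset X$ is its root system, every character of $X/\ZZ R$ is induced by an element of $\Xw(G)$.
\end{enumerate}
\end{enumerate}

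For a Levi subgroup $G$ of a split adjoint group we need two more properties. Let $P$ be a standard parabolic subgroup with Levi factor $M$. Consider the variety of conjugates $\wh P'$ of $\wh P$ with $t,h\in\wh P'$ and $x\in\Lie\wh P'$. Projection to the Levi quotient of $\wh P'$ gives a triple $(\bar t,\bar x,\bar h)$ for $\wh M$, defined up to conjugacy. Integrating over this variety with respect to the Euler characteristic, put
\[
J_P(t,x,h)=\int\Theta^M(\bar t,\bar x,\bar h)\,d\chi(\wh P').
\]

\begin{enumerate}[label=(L\arabic*),leftmargin=*,resume]
\item\label{L6} The virtual representations $r_P\Theta(t,x,h)$ and $J_P(t,x,h)$ have the same supercuspidal part. This is the weight decomposition of standard modules. Indeed, supercuspidal multiplicities in Jacquet modules are dimensions of generalised weight spaces for the Hecke algebra \cite{BK}. Standard modules are constructed from the homology of the variety of $\wh P'$ containing $(t,x)$, with coefficients in a cuspidal local system, and the weight on a connected component is $\bar t$. See \cite{KL}, \cite[\S\S8, 10]{Lu95b}, \cite[\S5]{Lu95a} and \cite{AMS}.

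\item\label{L7} \cite{Re01}, \cite[\S11]{ACR} Let $G$ be adjoint and $\phi$ bounded, and let $\mathfrak t$ be a Cartan subalgebra of $Z_{\wh G}(\phi)^\circ$, on which $A_\phi$ acts by pinned automorphisms. The elliptic pairing, recalled below, is
\[
\langle\pi(\phi,\rho),\pi(\phi,\rho')\rangle=\frac1{|A_\phi|}\sum_{a\in A_\phi}\det(1-a\mid\mathfrak t)\tr\rho(a)\,\overline{\tr\rho'(a)} .
\]
\end{enumerate}

We shall alter the parametrisation in three ways, each of which preserves these properties.
\begin{itemize}
\item Twist by an element of $\Xw(G)$ on one $\Xw(G)$-orbit of blocks, and on the blocks of Levi subgroups that lie under it.
\item For split $G$, replace $\rho$ by its dual on all blocks with cuspidal support on a given Levi subgroup.
\item For split $G$, permute the supercuspidal members of one of the packets in Table~\ref{table} below.
\end{itemize}

\subsection{Elliptic characters and transfer}

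Suppose $G(F)$ has compact centre. For class functions on the strongly regular elliptic elements, put
\[
\langle f,f'\rangle=\sum_T|W(G(F),T)|^{-1}\int_{T(F)}|D_G|\,f\,\overline{f'} .
\]
Here $T$ runs over the conjugacy classes of anisotropic maximal tori, $T(F)$ has volume $1$, and $D_G$ is the Weyl discriminant. Let $\E(G)$ be the span of Arthur's elliptic tempered characters.

\begin{enumerate}[label=(E\arabic*),leftmargin=*]
\item\label{E1} \cite{Ar93,Ka,SS} Restriction identifies $\E(G)$ with the space of restrictions of virtual characters to the elliptic set. This space is graded by cuspidal support, and the grading is orthogonal. The pairing of two integral virtual characters is an integer. A discrete series character lies in $\E(G)$, and pairing with it gives its coefficient in any tempered virtual character.

\item\label{E2} \cite[Proposition 3.5, Theorems 6.1 and 6.2]{Ar96} An element of $\E(G)$ is stable if and only if it is constant on stable elliptic classes. Let $G$ be quasi-split and $H$ an elliptic endoscopic datum. Stable elements of $\E(H)$ lift to $\E(G)$, and
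\[
\langle\Lift S,\Lift S'\rangle=|Z(\wh H)^\Gamma/Z|\sum_{\alpha\in\Out_G(H)}\langle S,\alpha S'\rangle .
\]
Lifts from inequivalent data are orthogonal. Lifts from $H\ne G$ have average zero on every stable elliptic class.

\item\label{E3} For any $G$, transfer commutes with parabolic induction and twisting, and with $\Au$ up to sign \cite{Hi}. In the setting of \ref{L6} one has \cite[Theorem 5.6]{Hi}
\[
r_P\Lift_hS=\sum_c\Lift^M_{\bar h_c}r_{P_c}S .
\]
Here $c$ runs over the components of the variety of $\wh P'$ that contain $h$. Each is a partial flag variety of $\wh H$, of type $P_c$, and $\bar h_c$ is the image of $h$ in the Levi quotient.
\end{enumerate}

Fargues--Scholze parameters are compatible with class field theory, twisting, central characters, products, Weil restriction, parabolic induction, and maps that induce an isomorphism of adjoint groups \cite[Theorem I.9.6]{FS}. Hence there is an orthogonal decomposition $\E(G)=\bigoplus_\lambda\E_\lambda(G)$ by Fargues--Scholze parameter.

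Let $G$ be quasi-split. A pair $(\phi,h)$ determines an unramified endoscopic datum $H$, with $\wh H=Z_{\wh G}(h)^\circ$, and a parameter $\phi_H$ for $H$. Call the pair \emph{elliptic} if $Z_{\wh G}(\phi,h)$ is finite. Then $H$ is elliptic and $\phi_H$ is discrete. Put
\[
n(\phi,h)=\#\{g\in Z_{\wh G}(\phi)/Z: ghg^{-1}\in hZ\}.
\]

\begin{lemma}\label{lem:norm}
Suppose that to each discrete unramified $\phi_H$ is attached a stable element of $\E(H)$ of squared norm $|A_{\phi_H}|$. Suppose these elements are pairwise orthogonal and depend equivariantly on $(H,\phi_H)$. Then the lifts attached to non-conjugate elliptic pairs $(\phi,hZ)$ are orthogonal, and the lift attached to $(\phi,h)$ has squared norm $n(\phi,h)$.
\end{lemma}

\begin{proof}
By \ref{E2}, two lifts are orthogonal unless the data are equivalent and the parameters lie in one $\Out_G(H)$-orbit. That happens exactly when the pairs are conjugate. The squared norm is the product of $|Z(\wh H)^\Gamma/Z|\,|A_{\phi_H}|=|Z_{\wh H}(\phi)/Z|$ and the order of the stabiliser of $\phi_H$ in $\Out_G(H)$. This stabiliser is $\{g\in Z_{\wh G}(\phi):ghg^{-1}\in hZ\}/Z_{\wh H}(\phi)$.
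\end{proof}

\subsection{Discrete series}

Let $e_G$ be the operator that averages over stable elliptic classes in $G(F)$. It is an orthogonal projection.

\begin{proposition}\label{prop:disc}
Let $G$ be quasi-split with compact centre.
\begin{enumerate}[label=\textup{(\alph*)}]
\item For discrete unramified $\phi$, the element $|A_\phi|\,e_G\pi_\phi$ has squared norm $|A_\phi|$ and equals
\[
\sum_{\FS(\pi)=\lambda_\phi}\frac{d(\pi)}{d(\pi_\phi)}\,\pi ,
\]
the sum being over unipotent discrete series.
\item Let $G$ be adjoint and $G_b$ an inner form. If $\pi$ is a unipotent discrete series of $G_b(F)$, then $\FS(\pi)=\lambda_\phi$ for a discrete unramified $\phi$, and $d_\pi(\bq)$ is proportional to $\gamma_\phi(\bq)$. For each $\lambda$, the sum $\sum_{\FS(\pi)=\lambda}d(\pi)\pi$ over unipotent discrete series of $G_b(F)$ is stable.
\end{enumerate}
\end{proposition}

\begin{proof}
We use induction on $\dim G$. Let $\phi$ be discrete, let $h\in A_\phi$ be non-trivial, and let $H$ be the resulting endoscopic group. Then $\dim H<\dim G$. Let $S_h\in\E(H)$ be the element given by (a) for $\phi_H$. These elements satisfy the hypotheses of Lemma~\ref{lem:norm}, since they are determined by their norms, by Fargues--Scholze parameters and by formal degrees.

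All constituents of $\Au S_h$ have Fargues--Scholze parameter $\lambda_{\phi_H}$. So the only spherical constituent is the dual of $\pi_{\phi_H}$, and its coefficient is $\pm1$. Now apply the fundamental lemma for the spherical Hecke algebra, which holds for all $p$ \cite{Ha,Ng}. It shows that the spherical representation with Satake parameter $\lambda_\phi$ occurs in $\Lift\Au S_h=\pm\Au\Lift S_h$ with a coefficient of absolute value $1$. By \ref{E1},
\[
|\langle\Lift S_h,\pi_\phi\rangle|=1 .
\]
As $h$ runs over the non-trivial conjugacy classes of $A_\phi$, the vectors $\Lift S_h$ are orthogonal to one another and to the stable elements. Their squared norms are $|Z_{A_\phi}(h)|$. Bessel's inequality gives
\begin{equation}\label{eq:bessel}
\|e_G\pi_\phi\|^2\le1-\sum_{[h]\ne1}\frac1{|Z_{A_\phi}(h)|}=\frac1{|A_\phi|}.
\end{equation}

Fix a real $\bq>1$, and let $D=\sum d_\pi(\bq)\pi$, summed over all unipotent discrete series. By Proposition~\ref{prop:D} and \ref{L3}, $D$ is stable. By Proposition~\ref{prop:e}, so is each component $D_\lambda\in\E_\lambda(G)$. Hence
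\[
d_{\pi_\phi}(\bq)=\langle D_{\lambda_\phi},\pi_\phi\rangle=\langle D_{\lambda_\phi},e_G\pi_\phi\rangle .
\]
The Cauchy--Schwarz inequality, with \eqref{eq:bessel}, \ref{L3} and \ref{L4}, now gives
\[
\|D_{\lambda_\phi}\|^2\ \ge\ |A_\phi|\,d_{\pi_\phi}(\bq)^2\ =\ \sum_\rho d_{\pi(\phi,\rho)}(\bq)^2 .
\]
Sum over the discrete $\phi$. The right-hand sides add up to $\|D\|^2$, and the left-hand sides add up to at most $\|D\|^2$. So every inequality used is an equality, and $D_\lambda=0$ unless $\lambda$ is some $\lambda_\phi$. Thus $\|e_G\pi_\phi\|^2=|A_\phi|^{-1}$ and
\begin{equation}\label{eq:Dlambda}
D_{\lambda_\phi}=\gamma_\phi(\bq)\,e_G\pi_\phi .
\end{equation}
Taking $\bq=q$ proves (a).

For (b), form the sum $D^b$ on $G_b$ in the same way. By Propositions~\ref{prop:e} and~\ref{prop:D}, $D^b_\lambda$ and $D_\lambda$ agree on stably conjugate elliptic elements, up to a fixed sign. So $D^b_\lambda$ is stable, and it vanishes unless $\lambda=\lambda_\phi$. In that case \eqref{eq:Dlambda} shows that it is $\gamma_\phi(\bq)$ times a vector independent of $\bq$.
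\end{proof}

\subsection{Stable distributions}\label{ssec:stable}

Let $M$ be a Levi subgroup of an adjoint group. Its centre is an induced torus, so $M(F)\to M_\ad(F)$ is surjective. Every irreducible unipotent representation of $M(F)$ is therefore a twist, by $\Xw(M)$, of a representation of $M_\ad(F)$.

\begin{proof}[Proof of Theorem~\ref{thm:A}]
We may assume that $G$ is absolutely simple. Both sides of (a) are determined by cuspidal support. So let $\sigma$ be a supercuspidal unipotent representation of a Levi subgroup $M$, and write $\lambda(\sigma)=\lambda_{\phi_\sigma}$.

Apply Proposition~\ref{prop:disc}(b) and \ref{L5}(i) to the simple factors of $M_\ad$. We obtain $z\in\Xw(M)$ such that
\[
\FS(\sigma\chi)=\lambda(\sigma\chi z)\qquad\text{for all }\chi\in\Xw(M).
\]
We claim that $z$ can be taken in the image of $\Xw(G)$. Since $Z(\wh M)=Z(\wh G)Z(\wh M)^\circ$, it is enough to treat the case in which $z$ is unramified.

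Let $M$ be maximal in a Levi subgroup $L$, and let $\chi$ be unramified. Suppose $\mu^L$ has a pole at $\sigma\chi$. Then $i_M^L(\sigma\chi)$ has an essentially square-integrable subquotient \cite{He04}. By Proposition~\ref{prop:disc}(b) for $L_\ad$, the parameter $\lambda(\sigma\chi z)$ is the infinitesimal parameter of a discrete parameter of $L$.

We now count eigenvalues, as in \cite{He06}. Let $t=\lambda(\sigma\chi z)(\Fr)$. Write $\mathfrak l_a$ and $\mathfrak m_a$ for the $a$-eigenspaces of $t$ on $\Lie\wh L$ and $\Lie\wh M$. For a discrete parameter $(t,x)$ of $L$, the map $\operatorname{ad}x:\mathfrak l_1\to\mathfrak l_q$ is surjective with kernel $\Lie Z(\wh L)^\Gamma$. The same holds for $M$. The $\gamma$-factor in \ref{L5}(ii) depends only on $t$, and its order of pole is
\[
(\dim\mathfrak l_q-\dim\mathfrak l_1)-(\dim\mathfrak m_q-\dim\mathfrak m_1)=\dim Z(\wh M)^\Gamma-\dim Z(\wh L)^\Gamma=1 .
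\]
So $\mu^L$ has a pole at $\sigma\chi z$. Thus translation by $z$ preserves the poles of every $\mu^L$.

Let $\alpha\in R$, in the notation of \ref{L5}(iii). For the corresponding $L$, the formula for the $c$-function shows that the poles are the points where $\alpha$ takes a value in $\{a^{\pm1}\}$, or in $\{a^{\pm1},-b^{\pm1}\}$. Here $a>1$, and $a>b>1$ in the second case, because all parameters of the Hecke algebra exceed $1$. Neither set is preserved by a non-trivial scalar. Hence $\alpha(z)=1$ for all $\alpha\in R$, and the claim follows from \ref{L5}(iii).

By equivariance, the same element of $\Xw(G)$ works on the whole $\Xw(G)$-orbit of the block. Twisting by it gives (a), for $G$ and for all its Levi subgroups.

For (b), choose a Levi subgroup for which $\phi$ is discrete. If it is not relevant for $G$, then $\phi$ has no enhancement and $S(\phi)=0$. Otherwise $S(\phi)=i_M^GS^M(\phi)$ by \ref{L1}. By (a) and \ref{L3}, $S^M(\phi)$ is proportional to $\sum d(\pi)\pi$, summed over the essentially square-integrable unipotent $\pi$ with $\FS(\pi)=\lambda_\phi$. This sum is stable by Proposition~\ref{prop:disc}(b) for $M_\ad$. Parabolic induction preserves stability.
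\end{proof}

\subsection{Jacquet modules}

Until the end of Section~\ref{ssec:several}, all groups are split and all parametrisations satisfy Theorem~\ref{thm:A}(a). The last paragraph of the proof above describes $S(\phi)$ intrinsically. So $S(\phi)$ does not depend on any remaining choice, and for a Levi subgroup $M$ the character $S^M(\phi)$ is a twist of a pull-back from $M_\ad$.

For any split $H$, write $\phi=z\phi^\ad$, where $z\in Z(\wh H)^\circ$ and $\phi^\ad$ is a parameter for $H_\ad$. Define $S^H(\phi)$ as the pull-back of $S^{H_\ad}(\phi^\ad)$, twisted by $z$. By equivariance this does not depend on the decomposition. It is stable, and it is compatible with parabolic induction.

For semisimple $H$ and discrete $\phi,\phi'$, Frobenius reciprocity gives
\[
\langle S^H(\phi),S^H(\phi')\rangle=\sum_\chi\langle\chi\otimes S^{H_\ad}(\phi^\ad),S^{H_\ad}(\phi'^{\,\ad})\rangle ,
\]
where $\chi$ runs over the characters of $H_\ad(F)$ trivial on the image of $H(F)$. A ramified $\chi$ contributes nothing, by Theorem~\ref{thm:A}(a). The unramified $\chi$ form the kernel of $\wh{H_\ad}\to\wh H$. So the sum counts the elements of $\wh H/Z(\wh H)$ that conjugate $\phi$ to $\phi'$. Hence Lemma~\ref{lem:norm} applies to the $S^H(\phi)$.

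In the next two lemmas, $G$ is a Levi subgroup of a split adjoint group.

\begin{lemma}\label{lem:indep}
Let $V$ be a unipotent virtual representation of $G(F)$. If $r_PV$ has zero supercuspidal part for every standard $P$, including $P=G$, then $V=0$.
\end{lemma}

\begin{proof}
By induction, $r_PV=0$ for all $P\ne G$. Hence $\Au V=\pm V$. We may assume that all constituents of $V$ have the same cuspidal support and a unitary central character.

Suppose some constituent is not tempered. Choose one whose Langlands datum $(P,\tau,\nu)$ has $|\nu|$ maximal. Then $\tau\otimes\nu$ occurs in its Jacquet module for the opposite of $P$, and in that of no other constituent \cite[XI.2]{BW}. This is a contradiction. So every constituent is tempered, and so is its Aubert dual. By Casselman's criterion the cuspidal exponents lie both in a pointed cone and in its negative. The cuspidal support $(M,\sigma)$ is therefore unitary.

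We show that $i_M^G\sigma$ is irreducible. Let $\phi$ be the parameter of $\sigma$, and put $s=\phi(\Fr)$. The group $K=Z_{\wh G}(s)$ is connected, since $\wh G$ has simply connected derived group. Its Levi subgroup $K_M=Z_{\wh M}(s)$ carries a cuspidal local system on the class of $\phi|_{\SL_2}$. By \cite[\S2]{Lu88}, $Z(K_M)^\circ$ is a maximal torus of $Z_{\wh G}(\phi)^\circ$, and its Weyl group there is all of $N_K(K_M)/K_M$. So $\wh M$ meets every component of $Z_{\wh G}(\phi)$. Thus $A_\phi$ is the same for $M$ and $G$, and irreducibility follows from \ref{L1}.

Now $V$ is a multiple of $i_M^G\sigma$, which has a non-zero supercuspidal Jacquet module. So $V=0$.
\end{proof}

\begin{lemma}\label{lem:J}
We have $r_P\Theta(t,x,h)=J_P(t,x,h)$. For $h=1$, the same formula holds for the characters $S^H$ of any split group $H$.
\end{lemma}

\begin{proof}
Let $Q\subset P$. By \ref{L6} for $M$ and Fubini's theorem for Euler integrals, the Jacquet module of $J_P$ along $Q\cap M$ has the same supercuspidal part as $J_Q$. By \ref{L6} for $G$, so does $r_Q\Theta$. Now apply Lemma~\ref{lem:indep} to $M$. The last assertion follows by pull-back from $H_\ad$.
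\end{proof}

\subsection{Endoscopic character identities}\label{ssec:endo}

Let $G$ be split, simple and adjoint. From the classification of cuspidal local systems \cite{Lu84} and the tables in \cite[\S7]{Lu95a} and \cite{Re00}, a parameter has at most one cuspidal enhancement, except in the cases of Table~\ref{table}.

\begin{table}[h]
\caption{Parameters with several cuspidal enhancements; $s=\phi(\Fr)$ has order $n$ modulo $Z$.}\label{table}
\[
\begin{array}{c|cccc}
Z_{\wh G}(s) & n=3 & n=4 & n=5 & n=6\\ \hline
G_2 & A_2 & & & \\
F_4 & 2A_2 & A_3+A_1 & & \\
E_6 & 3A_2 & & & \\
E_7 & & 2A_3+A_1 & & \\
E_8 & E_6+A_2 & D_5+A_3 & 2A_4 & A_5+A_2+A_1
\end{array}
\]
\end{table}

Each entry is a single conjugacy class of parameters. Its cuspidal enhancements are characters, and $\rho\mapsto\rho(s)$ is a bijection from them to the primitive $n$-th roots of unity. The supercuspidal members of its packet are the representations
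\[
\sigma_\zeta=\operatorname{cInd}_{G(\mathcal O_F)}^{G(F)}G[\zeta],\qquad\zeta\text{ a primitive $n$-th root of unity}.
\]
Here $G[\zeta]$ is the cuspidal unipotent character of $G(\FF_q)$ whose normalised Frobenius eigenvalue is $\zeta$.

We prove \eqref{eq:ECI} by induction on $\dim G$, and we may assume that $G$ is simple. Put $\Theta'(\phi,h)=\Lift_hS^H(\phi)$. It depends only on the conjugacy class of $(\phi,hZ)$, and $\Theta'(\phi,1)=S(\phi)$.

\smallskip\noindent\emph{Step 1: Levi subgroups.}
Let $M$ be a proper Levi subgroup. By induction, pull-back from $M_\ad$ and twisting, $M$ has a parametrisation that satisfies \eqref{eq:ECI}. Compare it with the parametrisation of $M$ that comes with that of $G$.

By Theorem~\ref{thm:A}(a), a supercuspidal representation has the same $\phi$ in both. It also has the same $\rho$, unless $M_\ad$ is of type $E_6$ or $E_7$. There the two cuspidal enhancements are dual, and may be interchanged for all unramified twists at once. If they are, we dualise $\rho$ on the blocks supported on $M$.

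The two parametrisations now agree on the supercuspidals of all proper Levi subgroups. By \ref{L6} and Lemma~\ref{lem:indep}, they agree on all standard modules. So \eqref{eq:ECI} holds for every proper Levi subgroup.

If $(\phi,h)$ is not elliptic, it centralises a non-trivial torus and hence lies in a proper $\wh M$. Then \eqref{eq:ECI} follows from \ref{L1} and \ref{E3}. We assume from now on that the pair is elliptic.

\smallskip\noindent\emph{Step 2: Jacquet modules.}
Let $P\ne G$. Apply \ref{E3}, then Lemma~\ref{lem:J} for $H$, then \eqref{eq:ECI} for $M$. This gives
\[
r_P\Theta'(\phi,h)=\sum_c\int_{\wh P'\in c}\Lift^M_{\bar h_c}S(\bar t,\bar x)\,d\chi=J_P(t,x,h)=r_P\Theta(\phi,h),
\]
where the integrals are over those $\wh P'$ that contain $(t,x)$. Let $\N$ be the span of the non-supercuspidal irreducible unipotent representations. It corresponds to a union of blocks. By Lemma~\ref{lem:indep},
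\begin{equation}\label{eq:N}
\Theta'(\phi,h)\text{ and }\Theta(\phi,h)\text{ have the same component in }\N .
\end{equation}

\smallskip\noindent\emph{Step 3: Non-discrete $\phi$.}
Here $\Theta(\phi,h)\in\N$. Since the pair is elliptic, $\phi$ is bounded and $Z_{\wh G}(\phi)^\circ$ is a torus, on which $h$ has $\det(1-h\mid\mathfrak t)$ fixed points. So \ref{L7} gives
\[
\|\Theta(\phi,h)\|^2=|Z_{A_\phi}(h)|\det(1-h\mid\mathfrak t)=n(\phi,h).
\]
By Lemma~\ref{lem:norm} this equals $\|\Theta'(\phi,h)\|^2$. By \eqref{eq:N}, the component of $\Theta'(\phi,h)\in\E(G)$ outside $\N$ has norm zero, so it vanishes.

\smallskip\noindent\emph{Step 4: Discrete $\phi$.}
Define $\pi'(\phi,\rho)\in\E(G)$ by
\[
\Theta'(\phi,h)=\sum_\rho\tr\rho(h)\,\pi'(\phi,\rho)\qquad(h\in A_\phi).
\]
By Lemma~\ref{lem:norm}, the $\Theta'(\phi,h)$ have the same inner products as the $\Theta(\phi,h)$. So the $\pi'(\phi,\rho)$, for all discrete $\phi$, are orthonormal. By \eqref{eq:N}, $\pi'(\phi,\rho)$ and $\pi(\phi,\rho)$ have the same component in $\N$.

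If $\rho$ is not cuspidal, comparing norms gives $\pi'(\phi,\rho)=\pi(\phi,\rho)$. If $\rho$ is cuspidal, $\pi'(\phi,\rho)$ has no component in $\N$. The cuspidal enhancements of $\phi$ have equal dimensions, so the identity for $h=1$ gives
\begin{equation}\label{eq:sum}
\sum_{\rho\text{ cuspidal}}\pi'(\phi,\rho)=\sum_{\rho\text{ cuspidal}}\pi(\phi,\rho).
\end{equation}
This proves \eqref{eq:ECI} for every $\phi$ outside Table~\ref{table}.

\subsection{Packets with several supercuspidal members}\label{ssec:several}

\begin{lemma}\label{lem:several}
For $\phi$ in Table~\ref{table}, the $\pi'(\phi,\rho)$ with $\rho$ cuspidal are the $\sigma_\zeta$ of its packet, in some order.
\end{lemma}

\begin{proof}
We use the operators $\tau_j$, the subgroup $G^0$ and the sign $\epsilon$ of Proposition~\ref{prop:twist}. If $n\ne5$, take $j=1$ and $h=s^\epsilon$. If $n=5$, take any $j$ prime to $|G(\FF_q)|$, choose $j'$ with $jj'\equiv1\bmod5$, and put $h=s^{\epsilon j'}$. In both cases $h^{\epsilon j}=s$ and $Z_{\wh G}(h)=Z_{\wh G}(s)$.

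Let $\phi_1$ be trivial on $W_F$ and equal to $\phi$ on $\SL_2$. The pair $(\phi_1,h)$ is elliptic, and $\phi_1$ is not in the table. So $\Theta'(\phi_1,h)=\Theta(\phi_1,h)$. The group $A_{\phi_1}$ is a symmetric group, so the coefficients of this character are rational.

The Springer correspondence misses exactly one pair for each of $G_2$, $F_4$ and $E_8$, and none for the adjoint groups $E_6$ and $E_7$. Hence the packet of $\phi_1$ consists of Iwahori-spherical representations, apart from one supercuspidal in the first three cases. We can therefore choose a rational $c$, zero for $E_6$ and $E_7$, such that
\[
\pi=\Theta(\phi_1,h)-cS(\phi_1)
\]
is a rational combination of Iwahori-spherical representations.

The stable character $S(\phi_1)$ is fixed by $\tau_j$. So Proposition~\ref{prop:twist}(a) gives
\begin{equation}\label{eq:tau}
\Theta'(\phi,h)=\pi^{[j]}+cS(\phi_1)
\end{equation}
on the elliptic elements of $G^0$. In fact \eqref{eq:tau} holds on all elliptic elements. For $G_2$, $F_4$ and $E_8$ we have $G^0=G(F)$. For $E_6$ and $E_7$ and $z\in Z$, the parameter $z\phi$ is conjugate to $\phi$, and the conjugating element takes $h=s^\epsilon$ into $hZ$. So $\Theta'(\phi,h)$ is fixed by $\Xw(G)$, and it vanishes outside $G^0$.

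Let
\[
v=\sum_{\rho\text{ cuspidal}}\rho(h)\,\pi'(\phi,\rho)
\]
be the component of $\Theta'(\phi,h)$ outside $\N$. Its squared norm is the number of primitive $n$-th roots of unity. By \eqref{eq:sum} and orthonormality, its pairing with the sum of the supercuspidal members of a discrete packet $\phi'$ is $0$ if $\phi'\neq\phi$, and is $\mu(n)$ if $\phi'=\phi$. Here $\mu$ is the M\"obius function.

Suppose $j=1$. By \eqref{eq:tau} and Proposition~\ref{prop:twist}(b), $v$ is a combination of unipotent supercuspidals. Those that are alone in their packet do not occur, by the pairing just computed. So, by the same proposition,
\[
v=\sum_ma_m\sum_{\zeta\text{ of order }m}\zeta\,\sigma_\zeta,\qquad a_m\in\mathbb Q,\qquad a_m\,\mu(m)=\delta_{mn}\,\mu(n),
\]
where $m$ runs over the entries of the table for $G$. Thus $a_m=0$ for $m\notin\{n,4\}$. If $n\ne4$, then $a_n=1$, and the norm of $v$ forces $a_4=0$. If $n=4$, the norm gives $a_4=\pm1$. For $n=3,4,6$ there are two cuspidal enhancements. The formula for $v$ and \eqref{eq:sum} are then two independent linear equations, whose solution is the one asserted.

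Suppose $n=5$. By Proposition~\ref{prop:twist}(c), the coefficient of $\sigma_\zeta$ in $v$ is $a\zeta^{j'}$, for $\zeta$ of order $5$. The pairing gives $a=1$, and the norm shows that $v$ has no other terms. So
\[
\sum_\rho\rho(s)^{\epsilon j'}\,\pi'(\phi,\rho)=\sum_\zeta\zeta^{j'}\sigma_\zeta
\]
for every non-zero $j'$ modulo $5$. The Vandermonde determinant gives $\pi'(\phi,\rho)=\sigma_\zeta$ with $\zeta=\rho(s)^\epsilon$.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm:B}]
Relabel the $\sigma_\zeta$ according to Lemma~\ref{lem:several}. Then \eqref{eq:ECI} holds for all pairs. It determines each $I(\phi,\rho)$ by Fourier inversion on $A_\phi$, which gives uniqueness.

The $S(\phi)$ are linearly independent, because standard modules are. Let $V$ be a stable unipotent virtual character. The $\Theta(\phi,h)$ span the unipotent virtual characters. Each is induced from a Levi subgroup $M$ in which the pair is elliptic modulo the centre. If $h$ is central in $\wh M$, the term is $S(\phi)$.

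After subtracting such terms, we have $V=\sum_Mi_M^GV_M$, where $M$ runs over conjugacy classes of Levi subgroups. Each $V_M$ is a combination of unramified twists of elements of $\E(M_\ad)$ that are lifted from proper elliptic endoscopic groups. By averaging, we may take $V_M$ invariant under the normaliser of $M$.

Suppose some $V_M\ne0$, and choose such an $M$ of maximal dimension. On the $G$-regular elliptic elements of $M(F)$, the formula for induced characters shows that $|D_G|^{1/2}V$ is a non-zero multiple of $|D_M|^{1/2}V_M$. So $V_M$ is constant on stable elliptic classes. By \ref{E2} it has average zero on each of them, so it vanishes on the elliptic set. Separating central characters and using \ref{E1} gives $V_M=0$, a contradiction.
\end{proof}

\subsection{ABV-packets}\label{ssec:ABV}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Let $C\subset V_t$ be an orbit and let $(x,\xi)$ be a generic conormal vector to $C$. Let $h\in Z_{\wh G}(t)$ have finite order and fix $(x,\xi)$. We take either $h=1$, or $(x,\xi)$ the vector attached to $\psi$ and $h\in Z_{\wh G}(\psi)$.

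Up to a shift that depends only on $C$, the stalk of $\operatorname{Evs}_C\mathcal F$ at $(x,\xi)$ is the stalk at $x$ of the vanishing cycles of $\mathcal F$ for the linear function $\xi$. The functor $\NEvs_C$ is obtained by tensoring with the dual of the rank one local system $\operatorname{Evs}_C\mathcal{IC}(C)$. See \cite[\S7]{CFMMX} and \cite[\S1.4]{CFZ}.

Let $Y\subset V_t$ be an $h$-stable Milnor fibre of $\xi$ at $x$. By the Lefschetz formula, the trace of $h$ on the vanishing cycles is, up to a fixed sign,
\[
\tr(h,\mathcal F_x)-\int_{Y^h}\tr(h,\mathcal F_y)\,d\chi(y).
\]
For $\mathcal F=\mathcal{IC}(C)[-\dim C]$ this is the non-zero number $\eta=1-\chi(Y^h\cap C)$. Take $\mathcal F=\mathcal P(\pi)^\sharp$, divide by $\eta$, and sum over $\pi$ using \ref{L2}. We obtain
\begin{equation}\label{eq:ABV}
\Theta_{\psi,h}=\eta^{-1}\Bigl(\Theta(t,x,h)-\int_{Y^h}\Theta(t,y,h)\,d\chi(y)\Bigr),
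\end{equation}
and the same formula with $h=1$ for $\Theta_C$.

So $\Theta_C$ is $S(t,x)$ plus a combination of the $S(t,y)$ with $y$ in strictly larger orbits. Stability follows from Theorem~\ref{thm:A}, and the basis statement from Theorem~\ref{thm:B}.

Finally, $V_t^h$ is the space $V_t$ for $H$, and $(x,\xi)$ is also the vector attached to $\psi$ as a parameter for $H$. The set $Y^h$ is the Milnor fibre of $\xi$ on $V_t^h$. Near $x$, the set $C\cap V_t^h$ is the orbit of $x$ for $H$. So $\Theta^H_{\psi,1}$ is given by \eqref{eq:ABV}, with the same $\eta$ and with $S^H(t,y)$ in place of $\Theta(t,y,h)$. Now apply \eqref{eq:ECI} term by term.
\end{proof}

\section{Deligne--Lusztig functions on elliptic elements}\label{sec:DL}

In Sections~\ref{ssec:hecke}--\ref{ssec:fdeg}, $G$ is quasi-split with compact centre, $W$ is its absolute Weyl group, and $G_b$, for $b\in H^1(F,G)$, are its pure inner forms. Let $\mathcal X$ be the disjoint union over $b$ of the sets of strongly regular elliptic conjugacy classes in $G_b(F)$. If $\gamma\in\mathcal X$ has centraliser $T$, its stable class in $\mathcal X$ is a torsor under
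\[
H^1(F,T)=X_*(T)_\Gamma=X^*(\wh T^\Gamma).
\]
A function on $\mathcal X$ is called \emph{stable} if it is constant on these classes. Put $\E=\bigoplus_b\E(G_b)$ and $\E_\lambda=\bigoplus_b\E_\lambda(G_b)$. The measure that defines the pairing on $\E$ is constant along stable classes.

\subsection{A Hecke operator}\label{ssec:hecke}

Fix a faithful self-dual representation $V$ of $\wh G$, with weight spaces $V_\nu$. Define
\[
(\T f)(\gamma)=\sum_{\nu\in X_*(T)}\dim V_\nu\;f(\nu\cdot\gamma).
\]
We use \cite[Proposition 6.4.5 and Theorem 6.5.2]{HKW}. For each irreducible summand of $V$ and each irreducible $\pi$, the corresponding term of $\T\pi$ is, up to sign, the elliptic character of an integral virtual representation. That representation is a stalk of a Hecke operator applied to $\pi$. Excursion operators commute with Hecke operators \cite[Chapter IX]{FS}, so its constituents have parameter $\FS(\pi)$. Thus $\T$ preserves each $\E_\lambda$, and it preserves the lattice of integral virtual characters.

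\begin{proposition}\label{prop:e}
A function $f$ is stable if and only if $\T f=(\dim V)f$. Averaging over the stable classes of $\mathcal X$ preserves each $\E_\lambda$, and $e_G$ preserves each $\E_\lambda(G)$.
\end{proposition}

\begin{proof}
On one stable class, $\T$ is diagonalised by the characters $\kappa\in\wh T^\Gamma$, with eigenvalues $\tr(\kappa\mid V)$. The eigenvalue is $\dim V$ only for $\kappa=1$. The groups $\wh T^\Gamma$ have bounded order, so only finitely many eigenvalues occur. Averaging is therefore a polynomial in $\T$. To obtain $e_G$, extend by zero from $G(F)$, average, restrict to $G(F)$, and multiply by $|H^1(F,G)|$.
\end{proof}

\subsection{Stability in every residual characteristic}

Let $T\subset G_b$ be an unramified anisotropic maximal torus. It determines a vertex of the building, with parahoric subgroup $P$, and an anisotropic maximal torus $\bar T\subset\bar P$ \cite{De}. For a character $\theta$ of $\bar T(\FF_q)$, let $f$ be the Deligne--Lusztig character $R_{\bar T}^\theta$, inflated to $P$ and extended by zero. For elliptic $\gamma$, define the finite sum
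\[
\R_{T,\theta}(\gamma)=\sum_{g\in G_b(F)/P}f(g^{-1}\gamma g).
\]
The $P^+$-invariants of a properly induced representation form a sum of properly Harish-Chandra induced representations of $\bar P(\FF_q)$. These are orthogonal to $R_{\bar T}^\theta$. By \cite{Ka}, the non-elliptic regular orbital integrals of $f$ therefore vanish, and $\R_{T,\theta}\in\E(G_b)$. Weyl's integration formula then gives
\begin{equation}\label{eq:pair}
\langle\pi,\R_{T,\theta}\rangle=\langle\pi^{P^+},R_{\bar T}^\theta\rangle_{\bar P(\FF_q)} .
\end{equation}
Now let $T\subset G$. Each $j\in H^1(F,T)$ gives an embedding of $T$ in some $G_b$, up to conjugacy. Put $\R^\st_{T,\theta}=\sum_j\R_{jT,j\theta}\in\E$.

\begin{theorem}\label{thm:DL}
For every $F$, the function $\R^\st_{T,1}$ is stable.
\end{theorem}

\begin{proof}
In Steps 1 and 2, $q$ is large in terms of the root datum of $G$, and $p$ is arbitrary. Call an element of $\bar T(\FF_q)$ \emph{generic} if its stabiliser in $W$ is trivial. Call a character generic if the corresponding element of the dual torus is. In both cases the non-generic ones make up a proportion $O(1/q)$.

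\smallskip\noindent\emph{Step 1: Generic $\theta$.}
Each $\R_{jT,j\theta}$ is, up to sign, the character of an irreducible supercuspidal representation \cite[Lemma 4.5.1]{DR}. So it is integral and has norm $1$.

Let $\mathcal X'$ be the union of the stable classes of those elements of $T(F)$ whose reduction is generic. An element $\gamma\in\mathcal X'$ fixes a single point of the building, and $|D_G(\gamma)|=1$. The formula for $R_{\bar T}^\theta$ on regular semisimple elements gives
\[
\R_{jT,j\theta}(\gamma)=\sum\theta(t),
\]
summed over the $t\in T(F)$ for which $j(t)$ is conjugate to $\gamma$. Summing over $j$ shows that $\R^\st_{T,\theta}$ is stable on $\mathcal X'$.

The Weyl conjugates of $\theta$ are distinct. So the same formula shows that the restriction of $\R_{jT,j\theta}$ to $\mathcal X'$ has squared norm at least $1-O(1/q)$. Its restriction to the complement of $\mathcal X'$ therefore has norm $O(q^{-1/2})$. Since $\T$ acts within stable classes and has norm at most $\dim V$, we get
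\[
\|(\T-\dim V)\,\R^\st_{T,\theta}\|^2=O(1/q).
\]
The left-hand side is an integer, by Section~\ref{ssec:hecke} and \ref{E1}. So it is zero, and $\R^\st_{T,\theta}$ is stable.

\smallskip\noindent\emph{Step 2: All $\theta$.}
Let $\gamma,\gamma'\in\mathcal X$ be stably conjugate. By the Deligne--Lusztig character formula,
\[
\R^\st_{T,\theta}(\gamma)-\R^\st_{T,\theta}(\gamma')=\sum_{t\in\bar T(\FF_q)}a_t\,\theta(t),
\]
where the $a_t$ do not depend on $\theta$. If $a_t\ne0$, the lift of $t$ of order prime to $p$ is geometrically conjugate to the prime-to-$p$ part of $\gamma$. So at most $|W|$ of the $a_t$ are non-zero.

If some $a_t$ is non-zero, the uncertainty principle for finite abelian groups shows that the sum is non-zero for a proportion at least $1/|W|$ of the $\theta$. For large $q$ this contradicts Step 1. Hence $\R^\st_{T,1}$ is stable for large $q$.

\smallskip\noindent\emph{Step 3: All $q$.}
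Fix stably conjugate $\gamma,\gamma'\in\mathcal X$. Let $F'/F$ be unramified of large prime degree $\ell$. The Galois group of $F'$ has the same image as $\Gamma$ in the automorphism groups of the cocharacter lattices of $T$ and of the centraliser of $\gamma$. So these tori remain anisotropic over $F'$. Restriction gives bijections $H^1(F,T)\to H^1(F',T)$ and $H^1(F,G)\to H^1(F',G)$, because $\ell$ is prime to their orders.

The group $\operatorname{Gal}(F'/F)$ permutes the terms of the sum that defines $\R_{jT,1}(\gamma)$ over $F'$, preserving their integer values. By Lang's theorem, the fixed terms are indexed by $G_b(F)/P$.

By Geck's theorem \cite{Ge20}, the Green functions over $\FF_{q^\ell}$ and over $\FF_q$ are congruent modulo $\ell$ on $\FF_q$-rational unipotent elements, provided $\ell$ does not divide the order of the group. Apply this to the connected centralisers of semisimple elements in the character formula, and again discard the free Galois orbits. We find that the two characters $R_{\bar T}^1$ are congruent modulo $\ell$ on $\bar P(\FF_q)$.

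Thus the values of $\R^\st_{T,1}$ at $\gamma$ over $F$ and over $F'$ are congruent modulo $\ell$, and likewise at $\gamma'$. By Step 2 over $F'$, the integer $\R^\st_{T,1}(\gamma)-\R^\st_{T,1}(\gamma')$ is divisible by every large prime. So it is zero.
\end{proof}

\subsection{Formal degrees}\label{ssec:fdeg}

Write $\varepsilon(\cdot)$ for $-1$ raised to the split rank. For an unramified torus $T$, write $|T|_\bq=\det(\bq-\Fr\mid X^*(T))$.

\begin{proposition}\label{prop:D}
For each real $\bq>1$ there is a stable element of $\E$ whose pairing with an irreducible representation $\pi$ of $G_b(F)$ is $\varepsilon(G_b)d_\pi(\bq)$ if $\pi$ is unipotent, and $0$ otherwise.
\end{proposition}

\begin{proof}
We take
\[
\sum_T\frac{\R^\st_{T,1}}{|W_T(F)|\,|T|_\bq},
\]
where $T$ runs over the stable classes of unramified anisotropic maximal tori and $W_T=N_G(T)/T$. This is stable by Theorem~\ref{thm:DL}. By \eqref{eq:pair} it is orthogonal to non-unipotent representations. A conjugacy class $T'\subset G_b$ occurs $|W_T(F)|/|W(G_b(F),T')|$ times among the $jT$. So it remains to prove that, for unipotent $\pi$,
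\begin{equation}\label{eq:dT}
d_\pi(\bq)=\varepsilon(G_b)\sum_{T'}\frac{\langle\pi,\R_{T',1}\rangle}{|W(G_b(F),T')|\,|T'|_\bq}.
\end{equation}
Compare \cite{CO15}.

The regular character of a finite reductive group is a combination of Deligne--Lusztig characters. So for a unipotent character $\chi$ of $\bar P_\mathfrak f(\FF_q)$ we have, as rational functions,
\[
\frac{\chi(1)}{|\bar P_\mathfrak f(\FF_q)|_{p'}}=\varepsilon(G_b)\sum_{\bar T}\frac{\varepsilon(\bar T)\,\langle\chi,R_{\bar T}^1\rangle}{|W_{\bar T}(\FF_q)|\,|\bar T|_\bq},
\]
summed over conjugacy classes of maximal tori. Insert this in \eqref{eq:deg}.

By \cite{De}, conjugacy classes of pairs $(\mathfrak f,\bar T)$ correspond to conjugacy classes of pairs $(T',\mathfrak f)$. Here $T'$ is an unramified maximal torus of $G_b$, and $\mathfrak f$ is a facet in the Frobenius-fixed part $\mathcal A$ of its apartment. The number $\langle\pi^{P_\mathfrak f^+},R^1_{\bar T}\rangle$ is independent of $\mathfrak f\subset\mathcal A$, by transitivity of Deligne--Lusztig induction.

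For fixed $T'$, the remaining weights sum to the orbifold Euler characteristic of $N_{G_b(F)}(T')/T'(\mathcal O_F)$ acting on $\mathcal A$. If $T'$ is isotropic, this group has a non-zero lattice of finite index, and the Euler characteristic is $0$. Otherwise $\mathcal A$ is a point, and it is $|W(G_b(F),T')|^{-1}$. With \eqref{eq:pair} this proves \eqref{eq:dT}.
\end{proof}

\subsection{The twisting operator}

Let $G$ now be split, simple and adjoint. Let $G^0\subset G(F)$ be the subgroup generated by the parahoric subgroups. Every elliptic element of $G^0$ lies in a parahoric subgroup. Let $\breve F$ be the completed maximal unramified extension of $F$, and write $\Fr$ also for its Frobenius.

Let $j\in\ZZ$, and let $\gamma$ lie in a parahoric subgroup $P$. By Lang's theorem there is an $a$ in the corresponding parahoric subgroup $\breve P\subset G(\breve F)$ with $a^{-1}\Fr(a)=\gamma^j$. Put
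\[
\tau_j\gamma=a\gamma a^{-1}\in G(F).
\]
Its conjugacy class depends only on that of $\gamma$. The same formula defines $\tau_j$ on the conjugacy classes of $\bar P(\FF_q)$, where $\tau_1$ is Asai's twisting operator.

For a virtual character $\pi$, let $\pi^{[j]}$ be the function on elliptic elements that equals $\pi\circ\tau_j$ on $G^0$ and $0$ elsewhere.

\begin{proposition}\label{prop:twist}
\leavevmode
\begin{enumerate}[label=\textup{(\alph*)}]
\item There is a sign $\epsilon$ such that, for every elliptic pair $(\phi,h)$,
\[
(\Lift_hS^H(\phi))\circ\tau_j=\Lift_hS^H(h^{\epsilon j}\phi)
\]
on the elliptic elements of $G^0$.
\item Let $\pi$ be a rational combination of irreducible Iwahori-spherical representations. Then $\pi^{[1]}$ is orthogonal to all non-unipotent irreducible representations. Moreover $\langle\pi^{[1]},\sigma_\zeta\rangle=a\zeta$, where $a\in\mathbb Q$ depends only on $\pi$ and the order of $\zeta$.
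\item Let $G=E_8$ and let $\pi$ be as in \textup{(b)}. Let $j$ be prime to $|G(\FF_q)|$, and let $jj'\equiv1\bmod5$. Then $\langle\pi^{[j]},\sigma_\zeta\rangle=a\zeta^{j'}$ for $\zeta$ of order $5$, with $a\in\mathbb Q$ independent of $\zeta$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Let $T$ be the centraliser of $\gamma$. The element $\tau_j\gamma$ is stably conjugate to $\gamma$. Its invariant is the class of $\gamma^j$ in Kottwitz's group $B(T)=X^*(\wh T^\Gamma)$.

Let $\delta\in H(F)$ be an image of $\gamma$. Replacing $\gamma$ by $\tau_j\gamma$ multiplies the transfer factor $\Delta(\delta,\gamma)$ by the value of this invariant at $h^{\pm1}$. By functoriality of the Kottwitz homomorphism for $T\subset H$, this value is $\chi_h(\delta)^{\epsilon j}$. Here $\chi_h$ is the unramified character of $H(F)$ attached to $h\in Z(\wh H)$, and $\epsilon$ depends only on conventions. Now use the formula for the lift on elliptic elements, and $\chi_h\otimes S^H(\phi)=S^H(h\phi)$.

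\smallskip
(b) We first compare orbital integrals, following Kottwitz \cite{Ko}. Let $f$ be a class function on $\bar P(\FF_q)$, inflated to $P$ and extended by zero. Let $\gamma$ be strongly regular and contained in some parahoric subgroup, and choose $a$ as above.

Multiplication by $a$ maps the points of $G(\breve F)/\breve P$ fixed by $\Fr$ and $\gamma$ bijectively to those fixed by $\Fr$ and $\tau_j\gamma$. It intertwines the actions of the two centralisers. Explicitly, let $g\in G(F)$ satisfy $y=g^{-1}\gamma g\in P$, and write $y^j=b^{-1}\Fr(b)$ with $b\in\breve P$. Then $g'=agb^{-1}$ lies in $G(F)$, and
\[
g'^{-1}(\tau_j\gamma)g'=byb^{-1}=\tau_jy .
\]
Hence
\begin{equation}\label{eq:orb}
O_\gamma(f\circ\tau_j)=O_{\tau_j\gamma}(f).
\end{equation}

Let $\mathfrak f$ run over the faces of an alcove, and let $\chi_\mathfrak f$ be the character of $\pi^{P_\mathfrak f^+}$. By \cite[III.4]{SS}, the function
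\[
\frac1{[G(F):G^0]}\sum_\mathfrak f\frac{(-1)^{\dim\mathfrak f}}{\operatorname{vol}(P_\mathfrak f)}\,\chi_\mathfrak f
\]
has orbital integral $\pi(\gamma)$ at elliptic $\gamma\in G^0$, and $0$ at all other strongly regular elements. So \eqref{eq:orb} and Weyl's integration formula give, for every irreducible $\pi'$,
\begin{equation}\label{eq:EP}
\langle\pi^{[j]},\pi'\rangle=\frac1{[G(F):G^0]}\sum_\mathfrak f(-1)^{\dim\mathfrak f}\bigl\langle\chi_\mathfrak f\circ\tau_j,\ \pi'^{P_\mathfrak f^+}\bigr\rangle .
\end{equation}

Each $\chi_\mathfrak f$ is a rational combination of principal series unipotent characters $\chi_E$, indexed by representations $E$ of the Weyl group of $\bar P_\mathfrak f$. For these we have the Shintani descent formula \cite[III.2.3]{DM}, taken with $m=1$:
\begin{equation}\label{eq:DM}
\chi_E\circ\tau_1=\sum_{\chi\text{ unipotent}}\langle R_E,\chi\rangle\,\omega_\chi\,\chi .
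\end{equation}
Here $R_E$ is the almost character of $E$, and $\omega_\chi$ is the normalised Frobenius eigenvalue. We fix the convention for $G[\zeta]$ so that $\omega_{G[\zeta]}=\zeta$ in this formula.

Only unipotent characters occur in \eqref{eq:DM}, which proves the first assertion. For $\pi'=\sigma_\zeta$, only the $[G(F):G^0]$ hyperspecial vertices contribute to \eqref{eq:EP}. They give $\langle\chi_0\circ\tau_j,G[\zeta]\rangle$, where $\chi_0$ is $\chi_\mathfrak f$ at one such vertex. The functions $R_E$ have rational values, and the $G[\zeta]$ with $\zeta$ of a given order are Galois conjugate \cite{Ge03}. So $\langle R_E,G[\zeta]\rangle$ is rational and depends only on the order of $\zeta$. This proves the second assertion.

\smallskip
(c) Choose $j'$ inverse to $j$ modulo $|G(\FF_q)|$, and write $f^{(k)}(g)=f(g^k)$. From $(\tau_jg)^j=\tau_1(g^j)$ we get
\[
\langle\chi_0\circ\tau_j,G[\zeta]\rangle=\langle\chi_0^{(j')}\circ\tau_1,G[\zeta]^{(j')}\rangle .
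\]
On characters, $f\mapsto f^{(j')}$ is Galois conjugation. It permutes the $\chi_E$, and it takes $G[\zeta]$ to $G[\zeta^{j'}]$ \cite{Ge03}. Now apply \eqref{eq:DM} as in (b).
\end{proof}

\end{document}
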